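\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\hinf}{H_{\infty}}
\newcommand{\ext}{\mathrm{Ext}}
\newcommand{\lext}{\mathrm{LExt}}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\elect}{\mathrm{Elect}}
\newcommand{\PP}{\mathbf{P}}

\title{Simpler Quadratic Extractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A degree-$d$ source is the image of a uniform string under a polynomial map of degree at most $d$ over $\F_2$. Chandrasekaran, Goodman and Zuckerman recently constructed an explicit extractor for $d=2$ and min-entropy $\mathrm{polylog}(n)$. We give a short proof of their theorem. It needs no rank combiner, no extractor for non-oblivious bit-fixing sources, and no separate analysis of affine sources. The first two are replaced by a leader election in which everyone vetoes a few players and the first player without a veto wins. The same proof works for every constant $d$, so it also extracts from $\mathrm{NC}^0$ sources of polylogarithmic min-entropy.
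\end{abstract}

\section{Introduction}

Randomized computation asks for uniform bits, while the randomness on hand is usually biased and correlated. An extractor is a deterministic procedure that closes this gap.

\begin{definition}[Extractors and Min-Entropy]
A function $\ext:\{0,1\}^n\to\{0,1\}^m$ extracts from a family of sources with error $\epsilon$ if $\ext(X)$ is within statistical distance $\epsilon$ of uniform for each $X$ in the family. It is explicit if it is computable in time $\mathrm{poly}(n)$. The min-entropy $\hinf(X)$ is the largest $k$ such that no outcome of $X$ has probability above $2^{-k}$.
\end{definition}

High min-entropy does not by itself make extraction possible, so one also restricts how the source is generated.

\paragraph{Algebraic Sources}
A \emph{degree-$d$ source} has the form $X=f(U_s)$, where $s$ is arbitrary and each coordinate of $f:\F_2^s\to\F_2^n$ has degree at most $d$. For $d=1$ these are the affine sources, for which Li reached polylogarithmic and later logarithmic entropy \cite{Li16,Li23}. Higher degrees were first handled over larger fields \cite{DGW09,BG13}. Over $\F_2$, the first extractor, due to Chattopadhyay, Goodman and Gurumukhani \cite{CGG24}, tolerates only about $\sqrt{\log n}$ missing bits of entropy. Chandrasekaran, Goodman and Zuckerman \cite{CGZ26} then extracted $k^{\Omega(1)}$ bits, with error $n^{-\Omega(1)}$, from quadratic sources of entropy $k\geq\log^C n$. They left higher degrees open. Their main theorem follows from the case $d=2$ of ours.

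\begin{theorem}[Extractors for polynomial sources, see Section~\ref{sec:main}]
\label{thm:main}
For each constant $d\geq1$ there is a constant $C$ with the following property. Whenever $k\geq\log^C n$, there is an explicit $\ext:\{0,1\}^n\to\{0,1\}^m$ with $m=k^{\Omega(1)}$ such that
\[
\ext(X)\approx_{O(1/n)}U_m
\]
for every degree-$d$ source $X$ over $\F_2$ with $\hinf(X)\geq k$.
\end{theorem}

Our main purpose is to simplify the proof. The argument of \cite{CGZ26} builds a new algebraic object called a rank combiner, and analyzes its correlation breaker once for affine sources and once for quadratic ones. It ends with the extractor for non-oblivious bit-fixing (NOBF) sources of \cite{CZ19,Li16}, which rests on a derandomized Ajtai--Linial function and on Braverman's theorem. We use neither the rank combiner nor the NOBF extractor, and we analyze the correlation breaker once. We cite three constructions: a linear seeded extractor and an advice correlation breaker, both of which \cite{CGZ26} also uses as black boxes, and a small-bias generator. We write the proof for general $d$ because this takes no additional step.

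\paragraph{Complexity-Theoretic Sources}
In a \emph{$d$-local} source \cite{DW12,Vio14}, every output bit reads at most $d$ of the uniform bits. The entropy required in \cite{CGZ26} is polylogarithmic for $d=2$, and $n^{1/3+\alpha}$ (for any constant $\alpha>0$) for larger constant $d$. A function of $d$ bits has degree at most $d$, so we obtain the following improvement.

\begin{corollary}[Extractors for $\mathrm{NC}^0$ sources]
Theorem~\ref{thm:main} holds for $d$-local sources, for every constant $d$.
\end{corollary}

\paragraph{AI Disclosure}
This paper, including its proofs, was written by an AI system.

\section{Notation}

Logarithms are in base two. We write $U_a$ and $U_\Omega$ for uniform elements of $\F_2^a$ and of a set $\Omega$, and $X\approx_\epsilon Y$ when the statistical distance $\dtv(X,Y)$ is at most $\epsilon$. For a sequence $(W_i)$ and an index set $T$, let $W_T=(W_i)_{i\in T}$. The degree of a map on an affine subspace is measured in any affine coordinates. A polynomial of degree at most $d$ in $a$ variables is specified by at most $(a+1)^d$ coefficients.

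Throughout, $d$ is fixed, $D=d+2$, and $n$ is sufficiently large in terms of $d$.

\section{Proof Overview}

As in \cite{CZ19,Li16,CGZ26}, we turn the source into the messages of $N=\mathrm{poly}(n)$ players, one for each seed of a linear seeded extractor. Player $i$ computes
\[
W_i=\lext(X,i),\qquad R_i=M_{W_i}X,\qquad S_i=\CB(W_i,R_i,i),
\]
where the $M_w$ are small-bias matrices and $\CB$ is a correlation breaker. Up to the choice of $M_w$, the last two steps are the construction of Chattopadhyay and Liao \cite{CL22} that is used in \cite{CGZ26}.

\subsection{Flagging Outcomes}
To reach an NOBF source, one needs most $W_i$ to be $N^{-t}$-close to uniform for a polylogarithmic $t$. A general seeded extractor cannot promise an error below $1/N$. The rank combiner of \cite{CGZ26} is there to bridge this gap.

We leave the error of $W_i$ as it is, and \emph{flag} player $i$ on those outcomes where $W_i$ takes a value that is more than twice as likely as under the uniform distribution. Flags are rare, and they appear only in the analysis. When the flag is down, a negligible set of values of $W_i$ is hit with negligible probability, and this is all that correlation breaking needs.

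\subsection{Electing a Leader}
The set of flagged players now depends on the outcome, so the guarantee of an NOBF extractor does not apply. However, a correlation breaker gives more than the NOBF definition records. A good message is independent of any few other messages, \emph{including bad ones}. Hence any $t$ players look as they would if the flagged players had to speak first.

An adversary who speaks first is easy to beat. Let each player veto about $\ln N$ players, so that only $\Theta(\log N)$ escape, and elect the first survivor. The flagged players are unlikely to include this survivor or to veto it. Two rounds of inclusion--exclusion show that the outcome is governed by the $t$-wise marginals. The rule is a relative of Feige's lightest-bin protocol \cite{Fei99}, which has been used for extraction in \cite{Li13,BCGSZ26}.

\subsection{One Analysis for All Degrees}
To analyze the messages we keep three ideas of \cite{CGZ26}: a dichotomy between ``pure'' sources and sources of lower degree, Cauchy--Schwarz, and conditioning by means of a random subspace and a Cohen--Tal partition \cite{CT15}. (They credit this use of \cite{CT15} to \cite{DG26}, and note that the last two ideas extend to higher degree.)

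We shorten the argument in three places. A birthday bound makes the generating map injective, which removes smooth min-entropy from the proof. Purity is defined by how often the top derivative vanishes, so that affine sources are just the pure sources of degree one. Finally, a single lemma yields both the dichotomy and the partition.

\section{Preliminaries}

\subsection{Definitions}
Let $\partial_vg(x)=g(x+v)+g(x)$. Each derivative lowers the degree. So if $g$ has degree at most $e$, where $e\geq 1$, its \emph{top derivative} $\partial^eg(v_1,\dots,v_e)=\partial_{v_1}\cdots\partial_{v_e}g(x)$ does not depend on $x$. We use two standard properties.

\begin{fact}
\label{fact:der}
Let $g$ have degree at most $e$, and let $V$ be a subspace of its domain.
\begin{enumerate}
\item The map $\partial^eg$ is symmetric and multilinear. If it vanishes on all $e$-subsets of a basis of $V$, then $g$ has degree at most $e-1$ on every coset of $V$.
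\item If $g$ has one output bit, then $|\E(-1)^{g(u+U_V)}|^{2^e}\leq\E_{v\in V^e}(-1)^{\partial^eg(v)}$ for every $u$.
\end{enumerate}
\end{fact}

Multilinearity follows from $\partial_{u+v}=\partial_u+\partial_v+\partial_u\partial_v$, and the values on $e$-subsets of the basis are the degree-$e$ coefficients of $g$ on any coset. The second item is Cauchy--Schwarz applied $e$ times (see \cite{VW08}).

\subsection{Results from Prior Work}

\begin{theorem}[Linear seeded extractor \cite{Li16}]
\label{thm:lext}
There is a constant $c$ such that for $c\log^8n\leq\ell^2\leq n$ there is an explicit $\lext:\F_2^n\times[N]\to\F_2^\ell$, linear in its first argument, where $N=n^{O(1)}$ is a power of two. If $\hinf(X)\geq\ell^2$ and $I$ is uniform on $[N]$ and independent of $X$, then $(\lext(X,I),I)\approx_{1/n^2}(U_\ell,I)$.
\end{theorem}

By adding unused seed bits we assume that $N\geq n^2$.

Advice correlation breakers go back to \cite{CGL16}. The next statement is the independent-source case of \cite[Definition~3.4 and Theorem~3.7]{Li23}, with its bounds relaxed to an unspecified polynomial.

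\begin{theorem}[Advice correlation breaker]
\label{thm:cb}
There is an integer $c_0\geq1$ such that whenever $\delta\leq1/2$ and $(t+\log N+m'+\log(\ell/\delta))^{c_0}\leq\rho\leq\ell$, there is an explicit $\CB:\F_2^\ell\times\F_2^\rho\times[N]\to\F_2^{m'}$ with the following property. Let $i\in T\subseteq[N]$ with $|T|\leq t$. Suppose that $W_T$ is independent of $R_T$, that $\hinf(W_i)\geq\rho$, and that $R_i$ is uniform. Then the strings $S_j=\CB(W_j,R_j,j)$ satisfy
\[
(S_i,S_{T\setminus\{i\}})\approx_\delta(U_{m'},S_{T\setminus\{i\}}).
\]
\end{theorem}

If $R_i$ is only $\Delta$-close to uniform, coupling it with a uniform string gives the same conclusion with error $\delta+2\Delta$.

The last result is a small-bias generator with its output arranged as a matrix.

\begin{theorem}[Small-bias matrices \cite{AGHP92}]
\label{thm:bias}
For even $\ell$ there are explicit matrices $M_w\in\F_2^{\rho\times n}$, indexed by $w\in\F_2^\ell$, such that $|\E_w(-1)^{\xi^\top M_wx}|\leq\rho n2^{-\ell/2}$ for all nonzero $\xi\in\F_2^\rho$ and nonzero $x\in\F_2^n$.
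\end{theorem}

\subsection{Additional Lemmas}
A \emph{random affine map} $\phi:\F_2^a\to\Omega$ is chosen uniformly among all affine maps into the affine space $\Omega$, injective or not. Its values are uniform and pairwise independent. The next lemma is a variant of the input reduction of \cite{CGG24}.

\begin{lemma}[Random Restriction]
\label{lem:restrict}
Let $g$ be any function on $\Omega$, and let $\phi:\F_2^a\to\Omega$ be a random affine map.
\begin{enumerate}
\item If $\hinf(g(U_\Omega))\geq3a$, then $g\circ\phi$ is injective with probability at least $1-2^{-a}$.
\item If $g$ has $b$ output bits and $a=3b$, then $\E_\phi\dtv\big(g(\phi(U_a)),g(U_\Omega)\big)\leq2^{-b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) There are fewer than $2^{2a}$ pairs of inputs, and each collides with probability at most $2^{-3a}$.

(2) Let $p_y=\Pr[g(U_\Omega)=y]$. The fraction of inputs that $g\circ\phi$ sends to $y$ has mean $p_y$ and variance at most $p_y2^{-a}$. So the expected distance is at most $\sum_y\sqrt{p_y2^{-a}}\leq2^{(b-a)/2}$.
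\end{proof}

We also use truncated inclusion--exclusion, a familiar tool in the study of limited independence \cite{EGLNV98}.

\begin{lemma}[Inclusion--Exclusion]
\label{lem:ie}
Let $G$ be an event, let $(E_i)$ be a family of at most $N$ events, and put $E_J=\bigcap_{i\in J}E_i$. Suppose that two probability measures $\PP,\PP^*$ differ by at most $\gamma$ on $G\cap E_J$ whenever $|J|\leq j$. Then on $G\setminus\bigcup_iE_i$ they differ by at most
\[
(N+1)^j\gamma+2\sum_{|J|=j}\PP^*(E_J).
\]
\end{lemma}
\begin{proof}
By the Bonferroni inequalities, $\PP(G\setminus\bigcup_iE_i)$ is within $\sum_{|J|=j}\PP(G\cap E_J)$ of $\sum_{|J|<j}(-1)^{|J|}\PP(G\cap E_J)$, and likewise for $\PP^*$. Compare the two term by term. There are at most $(N+1)^j$ sets $J$ with $|J|\leq j$.
\end{proof}

\section{Structure Theorem}

We show that a map whose top derivative often vanishes has lower degree on the cosets of a large subspace. The correlation inequality in the proof is a variant of one due to Lovett \cite{Lov19}. See \cite{CY25} for related results on isotropic subspaces.

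\begin{lemma}[Degree Reduction]
\label{lem:reduce}
Let $1\leq e\leq d$ and $q\geq2$. Let $g$ have degree at most $e$, and let $V$ be a subspace with $\dim V\geq q^D$ and $\Pr_{v\in V^e}[\partial^eg(v)=0]\geq2^{-q}$. Then there is a $q$-dimensional subspace on every coset of which $g$ has degree at most $e-1$.
\end{lemma}
\begin{proof}
Draw $v_1,\dots,v_q$ independently and uniformly from $V$. For each $e$-subset $J\subseteq[q]$, let $Z_J$ be the event that $\partial^eg((v_j)_{j\in J})=0$. We claim that
\[
\Pr\Big[\bigcap_JZ_J\Big]\geq\prod_J\Pr[Z_J]\geq2^{-q^{d+1}}.
\]
The product is the probability that all the events hold when each is evaluated on its own independent copies of the vectors. For $j=1,\dots,q$ in turn, merge all copies of $v_j$ into one vector. Once the other vectors are fixed, each event involving $v_j$ asks its copy to lie in some subspace of $V$. The codimension of an intersection is at most the sum of the codimensions, so merging does not lower the probability. This proves the claim.

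The vectors are linearly dependent with probability less than $2^{q-\dim V}\leq2^{-q^{d+1}}$. Hence some linearly independent choice satisfies every $Z_J$, and Fact~\ref{fact:der}(1) applies to its span.
\end{proof}

The first consequence is a weak form of a theorem of Cohen and Tal \cite{CT15}.

\begin{corollary}[Partition]
\label{cor:partition}
Let $0\leq e\leq d$, $q\geq2$ and $s\geq q^{D^e}$. If a map $g$ on $\F_2^s$ has degree at most $e$ and at most $q$ output bits, then $\F_2^s$ has a partition into affine subspaces of dimension at least $q$ on each of which $g$ is constant.
\end{corollary}
\begin{proof}
The case $e=0$ is trivial. For $e\geq1$, the map $\partial^eg$ is linear in its last argument, so it vanishes with probability at least $2^{-q}$. Apply Lemma~\ref{lem:reduce} with $q^{D^{e-1}}$ in place of $q$, and use induction on each coset.
\end{proof}

The second consequence is a decomposition into pure sources.

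\begin{definition}[Pure Source]
\label{def:pure}
A source $X=f(U_s)$ is $\ell$-pure if $f$ is injective and there are $1\leq e\leq d$ and an integer $q\geq\ell^D$, called the threshold, such that $\deg f\leq e$, $s\geq q^{D^d}$, and
\begin{equation}
\label{eq:pure}
\Pr_{v\in V^e}[\partial^ef(v)=0]\leq2^{-\ell}\quad\text{for every subspace $V$ with $\dim V\geq q$.}
\end{equation}
\end{definition}

\begin{theorem}
\label{thm:structure}
Let $s_0=\ell\geq2$ and $s_e=s_{e-1}^{D^{d+1}}$. Every degree-$d$ source of min-entropy at least $3s_d$ is $2^{-\ell}$-close to a convex combination of $\ell$-pure sources.
\end{theorem}
\begin{proof}
Compose the generating map with a random affine map from $\F_2^{s_d}$. This writes the source as a convex combination of degree-$d$ sources on $s_d$ variables. By Lemma~\ref{lem:restrict}(1), the non-injective ones have total weight at most $2^{-\ell}$.

Now let $f$ be injective of degree at most $e$ on $s_e$ variables, where $e\geq1$. If \eqref{eq:pure} holds with $q=s_{e-1}^D$, then the source is pure. Otherwise Lemma~\ref{lem:reduce}, with $s_{e-1}$ in place of $q$, splits the domain into cosets of dimension $s_{e-1}$ on which $f$ has degree at most $e-1$. Repeat on each coset. We never reach $e=0$, since an injective map on $\ell$ variables is not constant.
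\end{proof}

\section{Exploiting Purity}

For a pure source, almost every matrix $M_w$ extracts from all cosets of a given large subspace at once.

\begin{lemma}
\label{lem:cs}
Let $f(U_s)$ be $\ell$-pure with threshold $q$, let $\dim V\geq q$, and let $M_w$ be as in Theorem~\ref{thm:bias}. Put $\Delta_V(w)=\max_u\dtv(M_wf(u+U_V),U_\rho)$. Then
\[
\E_{w\in\F_2^\ell}\Delta_V(w)\leq2^\rho\big(2^{-\ell}+\rho n2^{-\ell/2}\big)^{1/2^d}.
\]
\end{lemma}
\begin{proof}
For $\xi\neq0$ let $\beta_\xi(w)=\max_u|\E(-1)^{\xi^\top M_wf(u+U_V)}|$. Fourier inversion gives $\Delta_V(w)\leq\sum_{\xi\neq0}\beta_\xi(w)$. With $e$ as in Definition~\ref{def:pure}, Jensen's inequality and Fact~\ref{fact:der}(2) give
\[
\Big(\E_w\beta_\xi(w)\Big)^{2^d}\leq\E_w\beta_\xi(w)^{2^e}\leq\E_{v\in V^e}\E_w(-1)^{\xi^\top M_w\partial^ef(v)}\leq2^{-\ell}+\rho n2^{-\ell/2}.
\]
The last step uses \eqref{eq:pure} for the tuples with $\partial^ef(v)=0$, and Theorem~\ref{thm:bias} for the others.
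\end{proof}

\section{Polynomial Correlation Breaking}

In this section we convert a pure source into a source of the following kind.

\begin{definition}[Locally Oblivious Source]
\label{def:oblivious}
A sequence $S=(S_1,\dots,S_N)$ of random $m'$-bit strings is $(\epsilon,t,\eta)$-locally oblivious if there are flags $B_1,\dots,B_N\in\{0,1\}$, jointly distributed with $S$, such that
\begin{enumerate}
\item $\Pr[\sum_iB_i>\epsilon N]\leq\eta$, and
\item $(B_T,S_T)\approx_\eta(B_T,S^*_T)$ whenever $|T|\leq t$, where $S^*$ is obtained from $S$ by replacing every $S_i$ that has $B_i=0$ with a fresh uniform string.
\end{enumerate}
\end{definition}

\begin{algorithm}[ht]
\caption{The Players' Messages}
\label{alg:messages}
\textbf{Input:} $x\in\F_2^n$. \qquad \textbf{Output:} $N$ strings of $m'$ bits each.

\smallskip
\textbf{Sub-Routines and Parameters:} Given an even integer $h\geq\log^2n$ and $m'\leq h^2$, set
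\[
t=h^4,\qquad\delta=2^{-h^5},\qquad\rho=h^{6c_0},\qquad\ell=\rho^{d+3},
\]
and assume that $\ell^2\leq n$. Take $\lext$ and $N$ from Theorem~\ref{thm:lext}, $\CB$ from Theorem~\ref{thm:cb}, and $M_w$ from Theorem~\ref{thm:bias}.

\smallskip
For each $i\in[N]$:
\begin{enumerate}
\item Compute $w_i=\lext(x,i)$.
\item Output $\CB(w_i,M_{w_i}x,i)$.
\end{enumerate}
\end{algorithm}

Theorem~\ref{thm:cb} applies because $t+\log N+m'+\log(\ell/\delta)\leq h^6$. With these parameters, $2^{-\rho}$, $2^{-\ell/6}$ and the bound in Lemma~\ref{lem:cs} are all at most $\delta$.

\begin{theorem}
\label{thm:oblivious}
On an $\ell$-pure source, the output of Algorithm~\ref{alg:messages} is $(2/n^2,t,10t\delta)$-locally oblivious.
\end{theorem}

Fix an $\ell$-pure source $X=f(U_s)$ with threshold $q$. Write $W_i=\lext(X,i)$, $R_i=M_{W_i}X$ and $S_i=\CB(W_i,R_i,i)$. Call a pair $(w,i)$ \emph{heavy} if $\Pr[W_i=w]>2\cdot2^{-\ell}$, and set $B_i=1$ exactly when $(W_i,i)$ is heavy. We need two lemmas. The first is the usual argument that extractors are samplers \cite{Zuc97}.

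\begin{lemma}[Few Flags]
\label{lem:flags}
$\Pr[\sum_iB_i>2N/n^2]\leq\delta$.
\end{lemma}
\begin{proof}
Since $f$ is injective, $\hinf(X)=s\geq\ell^2+\log(1/\delta)$. Let $\mu$ be the fraction of pairs that are heavy. Theorem~\ref{thm:lext} gives $2\mu\leq\Pr[(W_I,I)\text{ is heavy}]\leq\mu+1/n^2$, so $\mu\leq1/n^2$. Therefore every source of min-entropy at least $\ell^2$ produces a pair in this same set with probability at most $2/n^2$. If the lemma failed, then $X$ conditioned on $\sum_iB_i>2N/n^2$ would be a counterexample.
\end{proof}

The second lemma covers the domain by small affine pieces on which $W_T$ is constant and $R_i$ is close to uniform.

\begin{lemma}[Conditioning]
\label{lem:condition}
Let $i\in T\subseteq[N]$ with $|T|\leq t$. There is a distribution on affine maps $\Phi:\F_2^{3\rho}\to\F_2^s$ such that, for an independent $A=U_{3\rho}$:
\begin{enumerate}
\item $\Phi(A)$ is uniform, so we may take $X=f(\Phi(A))$;
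\item $W_T$, and hence $B_T$, is determined by $\Phi$;
\item $\E[(1-B_i)\Delta(\Phi)]\leq4\delta$, where $\Delta(\Phi)$ is the distance of $R_i$ from uniform given $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p(y)=(\lext(f(y),j))_{j\in T}$, a map of degree at most $d$. For a linear map $\Gamma:\F_2^{3\ell}\to\F_2^s$, let $p_\Gamma(y)$ be the list of coefficients of the polynomial map $z\mapsto p(y+\Gamma z)$. Then $p_\Gamma$ has degree at most $d$ and at most $t\ell(3\ell+1)^d\leq\ell^D\leq q$ output bits. For each $\Gamma$, fix a partition of $\F_2^s$ for $p_\Gamma$ as in Corollary~\ref{cor:partition}. Now sample as follows.
\begin{itemize}
\item Draw a random affine map $\psi(z)=u+\Gamma z$ from $\F_2^{3\ell}$ to $\F_2^s$. Let $u+V$ be the cell containing $u$ in the partition for $p_\Gamma$.
\item Draw $Z=U_{3\ell}$, and let $\Omega=\psi(Z)+V$.
\item Let $\Phi$ be a random affine map from $\F_2^{3\rho}$ to $\Omega$.
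\end{itemize}

(1) Fix $\Gamma$ and $Z$. The point $\Phi(A)$ is obtained by resampling the uniform point $u$ within its cell and then adding $\Gamma Z$. Both steps preserve uniformity.

(2) For $v\in V$ we have $p_\Gamma(u+v)=p_\Gamma(u)$, so $p(u+v+\Gamma Z)=p(u+\Gamma Z)$. Thus $p$ is constant on $\Omega$, and $W_T=p(\Phi(0))=p(\psi(Z))$.

(3) First fix $\psi$ and $Z$, which fixes $V$, $\Omega$ and $W_i$. Lemma~\ref{lem:restrict}(2), applied to $M_{W_i}f$ on $\Omega$, gives $\E_\Phi\Delta(\Phi)\leq2^{-\rho}+\Delta_V(W_i)$. The same lemma, applied to $\lext(f(\cdot),i)$ and $\psi$, shows that $(\psi,W_i)$ is $2^{-\ell}$-close to the product of its marginals. The subspace $V$ depends only on $\psi$, and each value of $W_i$ with $B_i=0$ has probability at most $2\cdot2^{-\ell}$. By Lemma~\ref{lem:cs},
\[
\E[(1-B_i)\Delta(\Phi)]\leq2^{-\rho}+2^{-\ell}+2\E_\psi\E_{w\in\F_2^\ell}\Delta_V(w)\leq4\delta.\qedhere
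\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oblivious}]
Lemma~\ref{lem:flags} gives the first condition of Definition~\ref{def:oblivious}. For the second, fix $T$ with $|T|\leq t$. For $i\in T$, let $K_i$ be the randomized operation that replaces $S_i$ with a fresh uniform string if $B_i=0$. We show that $K_i$ moves the distribution of $(B_T,S_T)$ by at most $10\delta$. Randomized operations do not increase distances, so applying all the $K_i$ in turn then moves it by at most $10t\delta$.

Take $\Phi$ and $A$ from Lemma~\ref{lem:condition}. Let $\Lambda$ record $B_T$ together with the polynomial maps $M_{W_j}f\circ\Phi:\F_2^{3\rho}\to\F_2^\rho$ for $j\in T$. Then $\Lambda$ is a function of $\Phi$ and is described by at most $t+t\rho(3\rho+1)^d\leq\ell/3$ bits. Given $\Lambda$, the flags $B_T$ and the number $\Delta(\Phi)$ are fixed, $R_T$ is a function of $A$, and $W_T$ is a function of $\Phi$. In particular, $R_T$ and $W_T$ are independent given $\Lambda$.

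The values of $\Lambda$ with probability below $2^{-\ell/2}$ have total probability at most $2^{-\ell/6}\leq\delta$. Condition on any other value. If $B_i=1$, then $K_i$ does nothing. If $B_i=0$, then every value of $W_i$ has conditional probability at most $2^{1-\ell}\cdot2^{\ell/2}\leq2^{-\rho}$, so by Theorem~\ref{thm:cb} the operation $K_i$ moves the conditional distribution by at most $\delta+2\Delta(\Phi)$. Averaging over $\Lambda$ gives a total of at most $\delta+\delta+8\delta$.
\end{proof}

\section{Election by Veto}

It remains to extract from locally oblivious sources. Let $N$ be a large power of two, and let $r$ be the largest integer with $(1-1/N)^{rN}\geq(\log N)/N$. Since $1/4\leq(1-1/N)^N\leq1/2$, we have $r\leq\log N$ and $(1-1/N)^{rN}\leq4(\log N)/N$.

\begin{definition}[The Election]
Read a string $S_i$ of $m'=r\log N+m$ bits as the message of player $i$. It consists of a list of $r$ players whom $i$ vetoes (any element of $[N]^r$) and an offer $O_i\in\{0,1\}^m$. The value $\elect(S)$ is the offer of the lowest-numbered player whom nobody vetoes, or $0^m$ if there is no such player.
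\end{definition}

\begin{theorem}
\label{thm:elect}
Let $m\geq50\log N$, $h=2m$, $\epsilon\leq1/(2\log N)$ and $\eta\leq2^{-h^4}$. If $S$ is $(\epsilon,h^4,\eta)$-locally oblivious, then $\elect(S)$ is $O(\epsilon\log^2N+1/N)$-close to $U_m$.
\end{theorem}
\begin{proof}
Let $\PP$ and $\PP^*$ be the laws of $(B,S)$ and $(B,S^*)$. Call player $b$ \emph{free} if no unflagged player vetoes $b$. Denote this event by $F_b$, and put $F_Q=\bigcap_{b\in Q}F_b$. Let $L$ be the first free player, with $L=\infty$ if there is none.

\paragraph{The ideal election}
Work under $\PP^*$, and condition on all flags and on the messages of the flagged players. Call the conditioning \emph{typical} if at most $\epsilon N$ players are flagged. In that case the unflagged players cast $\nu$ independent uniform vetoes, where $(1-\epsilon)rN\leq\nu\leq rN$. Each player is free with probability $\pi=(1-1/N)^\nu$, and since $4^{\epsilon r}\leq2$,
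\begin{equation}
\label{eq:pi}
\frac{\log N}{N}\leq\pi\leq\frac{8\log N}{N},\qquad\Pr[F_Q]=(1-|Q|/N)^\nu\leq\pi^{|Q|}.
\end{equation}
Conditioning on $F_b$ amounts to redrawing, from $[N]\setminus\{b\}$, each of these vetoes that hit $b$. Redrawing cannot destroy the event $L\geq b$. Hence $\Pr[L=b]=\pi\Pr[L\geq b\mid F_b]\geq\pi\Pr[L\geq b]$, and so
\begin{equation}
\label{eq:none}
\Pr[L=\infty]\leq(1-\pi)^N\leq1/N.
\end{equation}

\paragraph{Comparing the two elections}
Let $G$ be an event determined by the flags and messages of at most two players. We claim that for every $b\in[N]$,
\begin{equation}
\label{eq:transfer}
|\PP(G,L=b)-\PP^*(G,L=b)|\leq3\cdot2^{-h}.
\end{equation}
First fix $Q\subseteq[N]$ with $|Q|\leq h+1$. Let $E_i$ be the event that player $i$ is unflagged and vetoes a member of $Q$, so that $G\cap F_Q=G\setminus\bigcup_iE_i$. For $|J|\leq h^3$, the event $G\cap E_J$ involves at most $h^4$ players, and $\PP^*(E_J)\leq(r|Q|/N)^{|J|}$. By Lemma~\ref{lem:ie} with $j=h^3$, the two measures differ on $G\cap F_Q$ by at most
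\[
(N+1)^{h^3}\eta+2\Big(\frac{3r(h+1)}{h^3}\Big)^{h^3}\leq3\cdot2^{-h^3}.
\]
Here and below we use $\binom Nj\leq(3N/j)^j$ and $h\geq100\log N$.

Next, $G\cap\{L=b\}=(G\cap F_b)\setminus\bigcup_{a<b}F_a$. Apply Lemma~\ref{lem:ie} again, now with $j=h$ and $\gamma=3\cdot2^{-h^3}$. By \eqref{eq:pi}, and since the conditioning is atypical with probability at most $\eta$, the difference in \eqref{eq:transfer} is at most
\[
3(N+1)^h2^{-h^3}+2\binom Nh\Big(\Big(\frac{8\log N}{N}\Big)^h+\eta\Big)\leq3\cdot2^{-h}.
\]

\paragraph{The output}
Fix $o\in\{0,1\}^m$. Let $G_b$ be the event that $b$ is unflagged and offers $o$. Let $G_{b,i}$ be the event that, in addition, $i$ is flagged and vetoes $b$. If $L=b$ and no flagged player vetoes $b$, then $b$ is elected. Therefore
\[
\Pr[\elect(S)=o]\geq\sum_b\Big(\PP(G_b,L=b)-\sum_i\PP(G_{b,i},L=b)\Big).
\]
By \eqref{eq:transfer}, replacing $\PP$ with $\PP^*$ changes the right side by at most $3(N+N^2)2^{-2m}\leq2^{-m}/N$.

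Now condition as in the ideal election, and let $n_b$ be the number of flagged players who veto $b$. The offer of an unflagged player is uniform and independent of $L$, so the sum becomes
\[
2^{-m}\sum_{b\text{ unflagged}}\Pr[L=b]\,(1-n_b).
\]
This is always at least $-N2^{-m}$. For a typical conditioning we have $\Pr[L=b]\leq\pi$ and $\sum_bn_b\leq\epsilon rN$, so by \eqref{eq:none} it is at least $2^{-m}(1-1/N-\pi\epsilon N-\pi\epsilon rN)$. Atypical conditionings have probability at most $\eta\leq1/N^2$. Thus every $o$ is output with probability at least $2^{-m}(1-O(\epsilon\log^2N+1/N))$, which proves the theorem.
\end{proof}

\section{Polynomial Extractors}
\label{sec:main}

The extractor runs the election on the messages of Algorithm~\ref{alg:messages}:
\[
\ext(x)=\elect\Big(\big(\CB(w_i,M_{w_i}x,i)\big)_{i\in[N]}\Big),\qquad w_i=\lext(x,i).
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
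We may assume that $k\leq n$. With $\ell$ as in Algorithm~\ref{alg:messages}, the number $s_d$ of Theorem~\ref{thm:structure} equals $h^{C_0}$, where $C_0=6c_0(d+3)D^{d(d+1)}$. Set
\[
C=4C_0,\qquad m=\lceil k^{1/(2C_0)}\rceil,\qquad h=2m,\qquad m'=r\log N+m.
\]
Then $m\geq\log^2n\geq50\log N$ and $m'\leq h^2$. Also $s_d=O(\sqrt k)$, so $\ell^2\leq3s_d\leq k\leq n$. The requirements of Algorithm~\ref{alg:messages} are met, and $\ext$ runs in time $\mathrm{poly}(n)$.

By Theorem~\ref{thm:structure}, $X$ is $2^{-\ell}$-close to a convex combination of $\ell$-pure sources. On each of them the messages are $(2/n^2,h^4,10t\delta)$-locally oblivious by Theorem~\ref{thm:oblivious}, and $10t\delta\leq2^{-h^4}$. By Theorem~\ref{thm:elect}, the total error is $2^{-\ell}+O((\log^2n)/n^2)=O(1/n)$.
\end{proof}

\section{Open Directions}

We have spent polynomial factors freely, and our exponent is $C=(d+2)^{O(d^2)}$. Can the entropy requirement be brought down to $O(\log n)$ at constant error, as it has been for affine sources \cite{Li23}?

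The messages in Theorem~\ref{thm:oblivious} have negligible local error, but the election has polynomially small error, since a flagged player may win or veto the winner. Doron and Goodman \cite{DG26} achieve negligible error for affine sources of entropy $n^{4/5+\alpha}$. It would be interesting to have a comparable result for quadratic sources.

\end{document}
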